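\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\supp{\operatorname{supp}}

\begin{document}

\title[Two-frequency bilinear estimates]{Sharp two-frequency bilinear oscillatory integral estimates and bilinear Strichartz estimates below $L^2$ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hani proved a sharp $L^2\times L^2\to L^2$ bound for the product of two transversal oscillatory integral operators with different frequencies. We find the sharp $L^2\times L^2\to L^q$ bound for all $1\le q\le\infty$ and all pairs of frequencies, when the second fundamental forms of the associated hypersurfaces have rank at least $m$ on their common tangent space. There is no loss at any exponent, and Hani's theorem is the case $m=0$, $q=2$. As an application, the semiclassical high-low bilinear Strichartz estimate on a closed $d$-manifold is extended from $q=2$ to $\frac{d+3}{d+1}\le q\le2$.
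\end{abstract}

\maketitle

\section{Introduction}

Let $z=(t,x)\in\R\times\R^d$ and $\lambda,\mu\ge1$. This paper is about the product of
\[
T_\lambda f(z)=\int_{\R^d}e^{i\lambda\phi(z,\xi)}a(z,\xi)f(\xi)\,d\xi
\quad\text{and}\quad
\tilde T_\mu g(z)=\int_{\R^d}e^{i\mu\psi(z,\eta)}b(z,\eta)g(\eta)\,d\eta .
\]
The amplitudes are smooth and compactly supported. Near their supports the phases are real and smooth, and $\partial_\xi\nabla_z\phi$, $\partial_\eta\nabla_z\psi$ have rank $d$. For fixed $z$, the maps $\xi\mapsto\nabla_z\phi$ and $\eta\mapsto\nabla_z\psi$ therefore parametrize hypersurfaces $S_\phi,S_\psi\subset\R^{d+1}$, with unit normals $\nu_1(z,\xi)$ and $\nu_2(z,\eta)$. They are \emph{transversal} if
\begin{equation}\label{trans}
\nu_1(z,\xi)\wedge\nu_2(z,\eta)\ne0\quad\text{whenever }(z,\xi)\in\supp a,\ (z,\eta)\in\supp b .
\end{equation}
Denote by $\Lambda_q(\lambda,\mu)$ the best constant in
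\[
\|T_\lambda f\,\tilde T_\mu g\|_{L^q(\R^{d+1})}\le\Lambda_q(\lambda,\mu)\|f\|_2\|g\|_2 .
\]
Hani \cite[Theorem 1.1]{Ha} showed that \eqref{trans} alone gives
\begin{equation}\label{hani}
\Lambda_2(\lambda,\mu)\lesssim\lambda^{-d/2}\mu^{-1/2},\qquad\mu\le\lambda .
\end{equation}

For $q\neq2$ curvature matters, and most of what is known concerns extension operators, whose phases are linear in $z$. At equal frequencies, Wolff \cite{W} and Tao \cite{T2} proved $\Lambda_q\lesssim\lambda^{-(d+1)/q}$ for $q>\frac{d+3}{d+1}$, for the cone and the paraboloid respectively. Tao \cite{T1} reached the endpoint for the cone and allowed $\lambda\ne\mu$, with a loss of $(\lambda/\mu)^\epsilon$; see also \cite{LV}. Candy \cite{C} found the sharp dependence on the frequencies for general surfaces, above the endpoint. Temur \cite{Te} recently obtained the endpoint at equal frequencies for curved surfaces that satisfy a signature condition.

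For variable coefficients, Lee \cite{L} treated $\lambda=\mu$ and $q\ge\frac{d+3}{d+1}$ with a loss of $\lambda^\epsilon$, and Schippa and Tataru \cite{ST} proved estimates of this kind for rough Hamiltonian flows. Gan, Zhang and Zhu \cite{GZZ} solved the two-frequency problem for non-vanishing Gaussian curvature \emph{without} transversality. Here we solve the transversal problem. The curvature hypothesis is defined below, and is void when $m=0$.

\begin{theorem}\label{main}
Let $0\le m\le d-1$, and suppose that $S_\phi$ and $S_\psi$ are transversal and $m$-curved. Let $1\le\mu\le\lambda$, $1\le q\le\infty$, and put
\[
\kappa=\min\Big(\frac\lambda\mu,\mu\Big),\qquad\alpha=\frac1q-\frac12,\qquad\beta=\frac{m+4}{2q}-\frac{m+2}2 .
\]
Then $\Lambda_q(\lambda,\mu)\lesssim\lambda^{-\frac d2}\mu^{\frac d2-\frac{d+1}q}\,\Gamma_q$, where
\begin{equation}\label{gamma}
\Gamma_q=\begin{cases}
\mu^\beta,&1\le q\le\frac{m+2}{m+1},\\[2pt]
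\kappa^{\alpha-\beta}\mu^\beta,&\frac{m+2}{m+1}\le q\le\frac{m+4}{m+2},\\[2pt]
\kappa^\alpha,&\frac{m+4}{m+2}\le q\le2,\\[2pt]
(\lambda/\mu)^{(d-\frac m2)(\frac12-\frac1q)},&2\le q\le2+\frac4m,\\[2pt]
(\lambda/\mu)^{\frac d2-\frac{d+1}q},&2+\frac4m\le q\le\infty .
\end{cases}
\end{equation}
For each $d$ and $m$ there are phases and amplitudes satisfying the hypotheses for which the reverse inequality holds for all $q,\lambda,\mu$.
\end{theorem}

The substance of the theorem lies in the range $q<2$. The last two lines follow from \eqref{hani} and the linear theory. The third line gives the exact order of $\Lambda_q$ for \emph{every} non-trivial pair of operators satisfying the hypotheses (Proposition \ref{every}).

Consider the case $m=d-1$. For $\lambda=\mu$ we obtain Lee's estimate without the factor $\lambda^\epsilon$, endpoint included, and with no condition on signatures. For $d\ge3$, the bound in the third line is proved in \cite{GZZ} when $q\ge\frac{d+2}d$, and when $q\ge\frac d{d-1}$ if $\lambda\ge\mu^2$. These thresholds are optimal in the setting of that paper. Under our hypotheses they drop to $\frac{d+3}{d+1}$ and $\frac{d+1}d$. We have not found the second line in the literature for $\mu\ll\lambda\ll\mu^2$, even for extension operators.

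Here is the curvature condition. At any $(z,\xi,\eta)$ as in \eqref{trans}, the tangent spaces of the two hypersurfaces meet in the $(d-1)$-dimensional space $\{\nu_1,\nu_2\}^\perp$. We call $S_\phi$ \emph{$m$-curved} if the restriction of its second fundamental form to this space always has rank at least $m$, and similarly for $S_\psi$. For $m=d-1$ this is the usual hypothesis of bilinear restriction theory (cf.\ \cite{L,Te}). It is automatic if the second fundamental form is definite.

We derive Theorem \ref{main} from an asymmetric extension of \eqref{hani}: curvature of one surface lowers the power needed on the other factor.

\begin{theorem}\label{weighted}
Assume \eqref{trans} and that $S_\phi$ is $m$-curved. Let $\theta=\frac2{m+2}$. Then for all $\lambda,\mu\ge1$, in either order, and $\|f\|_2=\|g\|_2=1$,
\[
\int|\lambda^{\frac d2}T_\lambda f|^2\,|\mu^{\frac d2}\tilde T_\mu g|^{2\theta}\,dz
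\lesssim\Big[\min(\lambda,\mu^2)^{\frac m2}\min(\lambda,\mu)^{d-1-m}\Big]^\theta .
\]
\end{theorem}

The proof uses neither wave packets nor induction on scales. We treat the second factor as a weight and follow the $TT^*$ scheme of Stein and Tomas, in the dyadic form used by Keel and Tao \cite{KT}. The main step is Lemma \ref{disp}, a weighted $L^2$ bound that takes the place of the dispersive estimate.

\subsection{Bilinear Strichartz estimates}
Let $M$ be a closed Riemannian manifold of dimension $d\ge2$. We say that a function has frequency $N\ge1$ if it is spectrally supported where $N\le\sqrt{-\Delta}\le2N$. Using \eqref{hani} and the parametrix of Burq, G\'erard and Tzvetkov \cite{BGT}, Hani \cite[Theorem 1.2]{Ha} transferred Bourgain's bilinear estimate \cite{B} to $M$. His result contains the case $q=2$ of the following theorem.

\begin{theorem}\label{manifold}
There is $c=c(M)>0$ with the following property. Let $f_1,f_2$ be unit vectors in $L^2(M)$ with frequencies $N_1$ and $N_2\le cN_1$, and put $u_j=e^{it\Delta}f_j$. Then
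\begin{equation}\label{Mw}
\int_{|t|\le1/N_1}\int_M\Big(|u_1|^2|u_2|^{\frac4{d+1}}+|u_1|^{\frac4{d+1}}|u_2|^2\Big)\lesssim N_1^{-\frac2{d+1}},
\end{equation}
and for $\frac{d+3}{d+1}\le q\le2$,
\begin{equation}\label{Mq}
\|u_1u_2\|_{L^q([-\frac1{N_1},\frac1{N_1}]\times M)}\lesssim N_1^{\frac1q-1}N_2^{d+1-\frac{d+3}q}.
\end{equation}
\end{theorem}

Section \ref{s2} contains the proofs of Theorems \ref{main} and \ref{weighted}, and Section \ref{s3} that of Theorem \ref{manifold}. Section \ref{s4} gives a lower bound for general phases and discusses surfaces with different ranks. Throughout, $B_r$ is the ball of radius $r$ about the origin, and a decay exponent $N$ may be taken arbitrarily large.

\section{Proof of Theorem \ref{main}}\label{s2}

\subsection{Normalized phases}
Until \S\ref{concl} we fix $1\le m\le d-1$ and $\theta=\frac2{m+2}$. Write
\[
s=x_1,\qquad y=(t,x_2,\dots,x_d),\qquad\xi=(\xi_1,\xi',\xi'')\in\R\times\R^m\times\R^{d-1-m}.
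\]
The first wave will travel roughly along the $t$-axis and the second along the $s$-axis. We need to allow the curvature of the first surface to have a small size $\eps\in(0,1]$.

A pair of phases defined for $|z|,|\xi|,|\eta|<r_0$ is \emph{$(\eps,\delta)$-normalized} if $\phi$, $\eps^{-1}\partial_t\phi$ and $\psi$ are bounded in $C^\infty$ and, at the origin,
\begin{equation}\label{norm}
\begin{gathered}
|\partial_x\partial_\xi\phi-\mathrm{Id}|+|\eps^{-1}\partial_t\partial_\xi\phi|+|\partial_y\partial_\eta\psi-\mathrm{Id}|+|\partial_s\partial_\eta\psi|\le\delta,\\
|\det H|\ge r_0,\qquad\text{where }H=\eps^{-1}\partial_t\partial^2_{\xi'}\phi(0,0).
\end{gathered}
\end{equation}
The \emph{data} of the pair are $d$, $r_0$ and the $C^\infty$ bounds. We always take $\delta$ small in terms of the data. Constants denoted by $C$ or implicit in $O(\cdot)$ depend only on the data. Those implicit in $\lesssim$ may also depend on $\delta$, but never on $\lambda,\mu,\eps$. On balls of radius $C\delta$, the first line of \eqref{norm} holds with $O(\delta)$ on the right. Put
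\[
Uf(z)=\lambda^{\frac d2}\int e^{i\lambda\phi(z,\xi)}f(\xi)\,d\xi,\qquad
Vg(z)=\mu^{\frac d2}\int e^{i\mu\psi(z,\eta)}g(\eta)\,d\eta .
\]

\begin{proposition}\label{prop}
Let $(\phi,\psi)$ be $(\eps,\delta)$-normalized, with $\delta>0$ sufficiently small. If $f,g$ are supported in $B_\delta$, then for all $\lambda,\mu\ge1$,
\[
\int_{B_\delta}|Uf|^2|Vg|^{2\theta}\,dz\lesssim\Big[(\lambda/\eps)^{\frac m2}\min(\lambda,\mu)^{d-1-m}\Big]^\theta\|f\|_2^2\|g\|_2^{2\theta}.
\]
\end{proposition}

Two standard facts will be used repeatedly. The first is H\"ormander's $L^2$ bound for phases with invertible mixed Hessian \cite{Ho}. For $f,g$ supported in $B_{2\delta}$, and with $z$ restricted to $B_{C\delta}$, it gives
\begin{equation}\label{energy}
\sup_t\int|Uf|^2\,dx\lesssim\|f\|_2^2,\qquad\sup_s\int|Vg|^2\,dy\lesssim\|g\|_2^2 .
\end{equation}
The second is \emph{separation of variables}. Suppose that $c(z,\eta)$ and each of its $\eta$-derivatives are $\lesssim c^*(z)$ for $\eta\in B_{2\delta}$. Cutting off in $\eta$ and expanding in a Fourier series, we get for $\eta\in B_\delta$
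\begin{equation}\label{sep}
c(z,\eta)=\sum_{k\in\Z^d}c_k(z)e_k(\eta),\qquad|e_k|=1,\quad|c_k(z)|\lesssim(1+|k|)^{-N}c^*(z).
\end{equation}
The exponentials $e_k$ can be absorbed in $g$ without changing its norm. The same applies on rescaled cubes and with several frequency variables. In particular, Proposition \ref{prop} remains true if smooth amplitudes are inserted in $U$ and $V$.

\subsection{Summation over time separations}
For dyadic intervals of the same length $D$, write $I\sim I'$ if their closures are disjoint and their parents are adjacent. The squares $I\times I'$ partition $\R^2$ up to a null set, and $D\le|t-t'|\le4D$ on $I\times I'$. We write $\one_I$ for the indicator of $\{t\in I\}$, and $\|\cdot\|$ for the $L^2\to L^2$ norm.

\begin{lemma}\label{sum}
Let $\mathcal U:L^2(\R^d)\to L^2(B_\delta)$ satisfy $\|\one_I\mathcal U\|^2\lesssim|I|$ for all intervals $I$. Let $\rho\ge0$ be a bounded function such that
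\[
\|\rho^{\frac12}\one_I\,\mathcal U\mathcal U^*\one_{I'}\rho^{\frac12}\|\le A|I|^{-\frac m2}\quad\text{whenever }I\sim I'.
\]
Then $\|\rho^{\theta/2}\mathcal U\|^2\lesssim A^\theta$.
\end{lemma}

\begin{proof}
Dividing $\rho$ by $A$, we may take $A=1$. Let $K_D$ be the sum of $\one_I\mathcal U\mathcal U^*\one_{I'}$ over the pairs $I\sim I'$ of length $D$, so that $\mathcal U\mathcal U^*=\sum_DK_D$. For $j\in\Z$, let $P_j$ be multiplication by the indicator of $\{2^{-j}\le\rho^\theta<2^{1-j}\}$. Each interval has boundedly many partners, so
\[
\|P_jK_DP_k\|\lesssim\min\big(D,\ 2^{(j+k)(m+2)/4}D^{-m/2}\big).
\]
Taking $j=k$ and summing in $D$ gives $\|P_j\mathcal U\|^2\lesssim2^j$. This in turn implies $\|P_jK_D\|\lesssim2^{j/2}D^{1/2}$. Hence, for $j\le k$,
\[
2^{-\frac{j+k}2}\|P_j\mathcal U\mathcal U^*P_k\|\lesssim\sum_D\min\Big\{\Big(\frac D{2^k}\Big)^{\frac12},\Big(\frac{2^{(j+k)/2}}D\Big)^{\frac m2}\Big\}\lesssim2^{-\frac{k-j}8},
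\]
as one sees by splitting the sum at $D=2^{(j+3k)/4}$. The case $j>k$ follows by taking adjoints. Schur's test now bounds $\rho^{\theta/2}\mathcal U\mathcal U^*\rho^{\theta/2}$.
\end{proof}

\subsection{Case 1: $\lambda\le\mu$}
Fix $\chi\in C_0^\infty(B_{2\delta})$ with $0\le\chi\le1$ and $\chi=1$ on $B_\delta$. Let $\mathcal Uf$ be the restriction of $U(\chi f)$ to $B_\delta$. The kernel of $\mathcal U\mathcal U^*$ is
\[
K(z,w)=\lambda^d\int e^{i\lambda(\phi(z,\xi)-\phi(w,\xi))}\chi(\xi)^2\,d\xi .
\]
By \eqref{energy} and Lemma \ref{sum} with $\rho=|Vg|^2$, Proposition \ref{prop} for $\lambda\le\mu$ is a consequence of the next lemma.

\begin{lemma}\label{disp}
Let $\lambda\le\mu$ and $v=Vg$, where $\supp g\subset B_\delta$ and $\|g\|_2=1$. Let $I\sim I'$ have length $D$. If $G$ and $F$ are supported in $B_\delta\cap\{t\in I\}$ and $B_\delta\cap\{t\in I'\}$ respectively, then
\begin{equation}\label{dispest}
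\Big|\iint G(z)v(z)K(z,w)\overline{v(w)}F(w)\,dw\,dz\Big|\lesssim\lambda^{d-1}(\lambda\eps D)^{-\frac m2}\|F\|_2\|G\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $D\le2\delta$. All points below lie in $B_{C\delta}$. We denote the coordinates of $z$ by $t_z,x_z,s_z,y_z$, and put
\[
h=\eps D,\qquad\tau=\lambda h .
\]

\emph{Step 1: the non-stationary part.} For $|t_z-t_w|\le5D$ and $\xi\in B_{2\delta}$,
\[
\nabla_\xi\big(\phi(z,\xi)-\phi(w,\xi)\big)=x_z-x_w+O\big(\delta|x_z-x_w|+\delta h\big),
\]
and the higher $\xi$-derivatives are $O(|x_z-x_w|+h)$. So there is a constant $C_1$ such that, when $|x_z-x_w|\ge C_1\delta h$, integration by parts gives
\begin{equation}\label{tail}
|K(z,w)|\lesssim\lambda^d(1+\tau)^{-N}(1+\lambda|x_z-x_w|)^{-2}.
\end{equation}
If $\tau\le1$, this bound holds trivially for $|x_z-x_w|<C_1\delta h$ as well. By \eqref{energy},
\[
\sup_z\int_{B_\delta}(1+\lambda|s_z-s_w|)^{-2}|v(w)|^2\,dw\lesssim\lambda^{-1}.
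\]
Apply Cauchy--Schwarz, grouping $G(z)$ with $v(w)$ and $F(w)$ with $v(z)$. It shows that a kernel obeying \eqref{tail} contributes $\lesssim\lambda^{d-1}(1+\tau)^{-N}\|F\|_2\|G\|_2$ to \eqref{dispest}.

We may thus assume $\tau\ge1$ and multiply $K$ by a smooth cutoff adapted to the convex set
\[
\Omega=\{(z,w):\operatorname{dist}(t_z,I)<\tfrac D4,\ \operatorname{dist}(t_w,I')<\tfrac D4,\ |x_z-x_w|<2C_1\delta h\}.
\]
The cutoff equals one where $t_z\in I$, $t_w\in I'$ and $|x_z-x_w|\le C_1\delta h$.

\emph{Step 2: stationary phase in $\xi'$.} Introduce rescaled coordinates $Z=(t_z/D,x_z/h)$ and $W=(t_w/D,x_w/h)$. Write $Z_1=s_z/h$ and $W_1=s_w/h$, and let $W_\perp$ denote the other $d$ coordinates of $W$. Integrals are still taken with respect to $dz$ and $dw$. Call a function \emph{tame} if it is bounded, along with each derivative in $Z$, $W$ and the frequency variables, uniformly in $\lambda,\mu,\eps,I,I'$.

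The function $\Theta=h^{-1}(\phi(z,\xi)-\phi(w,\xi))$ is tame on $\Omega$, and
\[
\nabla_{\xi'}\Theta=O(\delta+|\xi|),\qquad\partial_{\xi'}^2\Theta=\frac{t_z-t_w}DH+O(\delta+|\xi|),\qquad\frac12\le\frac{|t_z-t_w|}D\le5 .
\]
Write $\omega$ for $\xi_1$, and let $|\omega|,|\xi''|\le2\delta$. By the inverse function theorem, $\xi'\mapsto\Theta$ has exactly one critical point $\xi'_c$ in a small ball whose radius depends only on the data. This point is non-degenerate and of size $O(\delta)$. Put $\xi_c=(\omega,\xi_c',\xi'')$ and $S=\Theta(z,w,\xi_c)$. The functions $\Theta,\xi_c,S$ are tame with bounds independent of $\delta$.

By stationary phase with parameters \cite[\S1.1]{So}, the function
$\tau^{m/2}e^{-i\tau S}\int e^{i\tau\Theta}\chi^2\,d\xi'$ is tame. So the truncated kernel equals
\begin{equation}\label{stat}
\lambda^d\tau^{-\frac m2}\int_{|\xi''|\le2\delta}k(z,w)\,d\xi'',\qquad k(z,w)=\int e^{i\tau S(z,w,\omega)}A(z,w,\omega)\,d\omega,
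\end{equation}
where $A$ is tame and supported in $\Omega\times\{|\omega|<2\delta\}$. We have suppressed the dependence on $\xi''$, which is absent if $m=d-1$. From now on $\xi''$ is fixed. It suffices to prove
\begin{equation}\label{goal}
|\mathcal I|\lesssim\lambda^{-1}\|F\|_2\|G\|_2,\qquad\mathcal I=\iint G(z)v(z)k(z,w)\overline{v(w)}F(w)\,dw\,dz .
\end{equation}

Since $\xi'_c$ is critical, $\partial_{Z_1}S=(\partial_s\phi)(z,\xi_c)$ and $\partial_{W_1}S=-(\partial_s\phi)(w,\xi_c)$. Also $\partial_s\partial_{\xi_1}\phi=1+O(\delta)$ and $\partial_s\partial_{\xi'}\phi=O(\delta)$. The chain rule therefore gives
\begin{equation}\label{Sder}
\partial_\omega\partial_{Z_1}S=1+O(\delta),\qquad\nabla_W\partial_{Z_1}S=O(\delta),\qquad\partial_\omega\partial_{W_1}S=-1+O(\delta).
\end{equation}

\emph{Step 3: Cauchy--Schwarz.} Expanding only the factor $\overline{v(w)}$, we have
\[
\mathcal I=\iint G(z)\overline{g(\eta)}\Big[\mu^{\frac d2}\chi(\eta)v(z)\int k(z,w)e^{-i\mu\psi(w,\eta)}F(w)\,dw\Big]dz\,d\eta .
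\]
Cauchy--Schwarz in the pair $(z,\eta)$ yields
\begin{equation}\label{CS}
|\mathcal I|^2\le\|G\|_2^2\iint J(w,\tilde w)L(w,\tilde w)F(w)\overline{F(\tilde w)}\,dw\,d\tilde w,
\end{equation}
where
\[
J=\int|v(z)|^2k(z,w)\overline{k(z,\tilde w)}\,dz,\qquad
L=\mu^d\int e^{-i\mu(\psi(w,\eta)-\psi(\tilde w,\eta))}\chi(\eta)^2\,d\eta .
\]
We will show that $J$ decays inside a cone
\[
\mathcal C(c)=\{(w,\tilde w):|W_\perp-\tilde W_\perp|\le c|W_1-\tilde W_1|\}
\]
and that $L$ decays outside a narrower one. The constant $c$ is small in terms of the data, and $\delta$ is small in terms of $c$.

\emph{Step 4: the kernel $J$.} We claim that for every multi-index $\gamma$,
\begin{equation}\label{J}
|(\tau^{-1}\partial_{W,\tilde W})^\gamma J|\lesssim\begin{cases}\lambda^{-1}(1+\tau|W-\tilde W|)^{-N}&\text{on }\mathcal C(c),\\ \lambda^{-1}&\text{everywhere.}\end{cases}
\end{equation}
Applying $\tau^{-1}\partial_W$ to $k$ only changes its tame amplitude. So it is enough to treat $\gamma=0$, allowing different amplitudes $A,\tilde A$ in the two factors. The second bound follows by Cauchy--Schwarz from the first one on the diagonal $w=\tilde w$. To prove the first, expand $|v|^2$:
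\[
J=\mu^d\int g(\eta)\overline{g(\tilde\eta)}\,e^{i\mu(\psi(z,\eta)-\psi(z,\tilde\eta))}e^{i\tau P}A(z,w,\omega)\overline{\tilde A(z,\tilde w,\tilde\omega)}\,dz\,d\omega\,d\tilde\omega\,d\eta\,d\tilde\eta,
\]
where $P=S(z,w,\omega)-S(z,\tilde w,\tilde\omega)$.

We integrate by parts along two vector fields that annihilate the first exponential. Let $\Xi(z,\eta,\tilde\eta)$ be the average of $\partial_\eta\nabla_z\psi(z,\cdot)$ over the segment from $\tilde\eta$ to $\eta$. Then
\[
\nabla_z(\psi(z,\eta)-\psi(z,\tilde\eta))=\Xi\,(\eta-\tilde\eta).
\]
The $s$-row of $\Xi$ is $\Xi_s=O(\delta)$, and the other rows form a matrix $\Xi_y=\mathrm{Id}+O(\delta)$. Thus
\[
Y_1=h\big(\partial_{s_z}-\Xi_s\Xi_y^{-1}\nabla_{y_z}\big),\qquad Y_2=\partial_\omega+\partial_{\tilde\omega}
\]
both annihilate $\psi(z,\eta)-\psi(z,\tilde\eta)$. Because $h\le D$, we have $Y_1=\partial_{Z_1}+O(\delta)\cdot\nabla_Z$, with tame coefficients that do not depend on $w,\tilde w,\omega,\tilde\omega$. On $\mathcal C(c)$, the mean value theorem and \eqref{Sder} give
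\begin{align*}
|Y_1P|&\ge\tfrac12|\omega-\tilde\omega|-C\delta|W_1-\tilde W_1|,\\
|Y_2P|&\ge(\tfrac12-Cc)|W_1-\tilde W_1|-C|\omega-\tilde\omega| .
\end{align*}
Add $4C$ times the first inequality to the second. For small $c$ and $\delta$ we obtain
\[
|Y_1P|+|Y_2P|\gtrsim R:=|W-\tilde W|+|\omega-\tilde\omega| .
\]

The quantity $R$ is constant along $Y_1$ and $Y_2$. By the mean value theorem again, the functions $p_j=Y_jP/R$ are bounded together with all their derivatives in $Z,\eta,\tilde\eta$ and along $Y_2$. The operator
\[
\frac{p_1Y_1+p_2Y_2}{i\tau R(p_1^2+p_2^2)}
\]
fixes the product of the two exponentials. For each value of $\omega-\tilde\omega$ with $\tau R\ge1$, we integrate by parts $N$ times with this operator. For the other values we do nothing. The resulting amplitude and its $(\eta,\tilde\eta)$-derivatives are $\lesssim(1+\tau R)^{-N}$, and they vanish unless $|s_z-s_w|\le h$.

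Now fix $\omega,\tilde\omega$ and separate the variables $\eta,\tilde\eta$ by \eqref{sep}. The integral in $(z,\eta,\tilde\eta)$ is bounded by $(1+\tau R)^{-N}$ times a rapidly convergent combination of the integrals
\[
\int_{B_{C\delta}\cap\{|s_z-s_w|\le h\}}|V(e_ng)(z)|\,|V(e_{\tilde n}g)(z)|\,dz,\qquad n,\tilde n\in\Z^d .
\]
Each of these is $\lesssim h$ by \eqref{energy}. Integrating in $\omega,\tilde\omega$ gives
\[
|J|\lesssim h\tau^{-1}(1+\tau|W-\tilde W|)^{1-N}.
\]
Since $h\tau^{-1}=\lambda^{-1}$, this proves \eqref{J}.

\emph{Step 5: the kernel $L$.} Tile space by boxes $Q$ that are cubes of side $1/\tau$ in the coordinates $W$. Only boxes meeting $B_\delta$ matter. Let $r(Q,\tilde Q)$ be $\tau$ times the distance between the centers in these coordinates. Each box has width $1/\lambda$ in $s$, and $\bar L$ is the kernel of $V\chi^2V^*$. So \eqref{energy} gives
\begin{equation}\label{L1}
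\|\one_QL\one_{\tilde Q}\|\lesssim\lambda^{-1}.
\end{equation}
Outside $\mathcal C(c/4)$ we have $|y_w-y_{\tilde w}|\ge h|W_\perp-\tilde W_\perp|\ge\frac c4|s_w-s_{\tilde w}|$. Therefore
\[
|\nabla_\eta(\psi(w,\eta)-\psi(\tilde w,\eta))|\ge|y_w-y_{\tilde w}|-C\delta|w-\tilde w|\gtrsim|w-\tilde w|,
\]
and $|L|\lesssim\mu^d(\mu|w-\tilde w|)^{-N-d-1}$ there. Suppose that $r=r(Q,\tilde Q)$ is large and that $Q\times\tilde Q$ misses $\mathcal C(c/4)$. On this product $|w-\tilde w|\gtrsim r/\lambda\ge r/\mu$, so Schur's test gives
\begin{equation}\label{L2}
\|\one_QL\one_{\tilde Q}\|\lesssim\mu^{-1}r^{-N}\le\lambda^{-1}r^{-N}.
\end{equation}

\emph{Step 6: the product $JL$.} By \eqref{J}, we can expand $J$ on $Q\times\tilde Q$ in a Fourier series whose coefficients have absolute sum $\lesssim\lambda^{-1}$. If the doubled boxes satisfy $2Q\times2\tilde Q\subset\mathcal C(c)$, the sum is $\lesssim\lambda^{-1}r^{-N}$. Multiplying a kernel by an exponential in $(w,\tilde w)$ does not change its operator norm.

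For large $r$, either $2Q\times2\tilde Q\subset\mathcal C(c)$ or $Q\times\tilde Q$ misses $\mathcal C(c/4)$. We use \eqref{L1} in the first case and for bounded $r$, and \eqref{L2} in the second case. For all pairs of boxes, the pointwise product $JL$ thus satisfies
\[
\|\one_Q(JL)\one_{\tilde Q}\|\lesssim\lambda^{-2}(1+r(Q,\tilde Q))^{-N}.
\]
Summing by Schur's test, we get $\|JL\|\lesssim\lambda^{-2}$. By \eqref{CS} this is \eqref{goal}.
\end{proof}

\subsection{Case 2: $\lambda>\mu$}
As is customary for high-low interactions (cf.\ \cite{LV}), we cut the high frequency into cubes of the size of the low one. Each cube will fall under Case 1, with a smaller $\eps$.

Let $\|g\|_2=1$, $\sigma=\mu/\lambda$ and $E=[(\lambda/\eps)^{m/2}\mu^{d-1-m}]^\theta$. Write $f=\sum_{n\in\Z^d}f_n$, where $f_n$ is the restriction of $f$ to the cube of side $\delta\sigma/d$ centered at $\xi^n=\delta\sigma n/d$. Only $|\xi^n|\le2\delta$ occurs.

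\emph{A single cube.} Use the coordinates $(t,X)$, where $X=\nabla_\xi\phi(z,\xi^n)-\nabla_\xi\phi(0,\xi^n)$. This change of variables is a diffeomorphism on a ball whose radius depends only on the data, and its derivative at the origin is $\mathrm{Id}+O(\delta)$. Taylor's formula gives
\begin{gather*}
\lambda\phi(z,\xi^n+\sigma\zeta)=\lambda\phi(z,\xi^n)+\mu\nabla_\xi\phi(0,\xi^n)\cdot\zeta+\mu\phi_n(t,X,\zeta),\\
\phi_n=X\cdot\zeta+\sigma\int_0^1(1-r)\,\partial_\xi^2\phi(z,\xi^n+r\sigma\zeta)[\zeta,\zeta]\,dr .
\end{gather*}
The first two terms contribute unimodular factors depending on $z$ alone and on $\zeta$ alone. Differentiation in $t$ at fixed $X$ is the vector field
\[
\partial_t-\eps\,\Upsilon\cdot\nabla_x,\qquad\Upsilon=\big((\partial_x\nabla_\xi\phi)^{-1}\eps^{-1}\partial_t\nabla_\xi\phi\big)(z,\xi^n).
\]
Here $\Upsilon$ is bounded in $C^\infty$ and $\Upsilon(0)=O(\delta)$. Hence $(\eps\sigma)^{-1}\partial_t\phi_n$ is bounded in $C^\infty$, and at the origin
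\[
\partial_X\partial_\zeta\phi_n=\mathrm{Id},\qquad\partial_t\partial_\zeta\phi_n=0,\qquad(\eps\sigma)^{-1}\partial_t\partial_{\zeta'}^2\phi_n=H+O(\delta).
\]
So in the new coordinates $(\phi_n,\psi)$ is $(\eps\sigma,C\delta)$-normalized, with data controlled by the original ones. Apply Case 1, with both frequencies equal to $\mu$, to a modulation of $\sigma^{d/2}f_n(\xi^n+\sigma\zeta)$. Since $\mu/(\eps\sigma)=\lambda/\eps$, we get
\begin{equation}\label{cube}
\int_{B_{2\delta}}|Uf_n|^2|Vg|^{2\theta}\,dz\lesssim E\|f_n\|_2^2 .
\end{equation}

\emph{Orthogonality.} We first smooth the weight. Take the supremum of $\one_{B_\delta}|Vg|^{2\theta}$ over the ball of radius $\delta/(2\mu)$ about each point, and convolve the result with a non-negative mollifier of the same radius. This produces $\varrho\ge\one_{B_\delta}|Vg|^{2\theta}$, supported in $B_{2\delta}$, with
\[
\mu^{-|\gamma|}|\partial^\gamma\varrho(z)|\lesssim\sup_{|w|\le\delta}|Vg(z+w/\mu)|^{2\theta}.
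\]
Passing from $Vg(z)$ to $Vg(z+w/\mu)$ inserts the amplitude $e^{i\mu(\psi(z+w/\mu,\eta)-\psi(z,\eta))}$, whose $\eta$-derivatives are bounded uniformly in $z,w,\mu$. So \eqref{sep} gives
\[
\mu^{-|\gamma|}|\partial^\gamma\varrho|\lesssim\varrho^*:=\one_{B_{2\delta}}\sum_{k\in\Z^d}(1+|k|)^{-d-1}|V(e_kg)|^{2\theta}.
\]
Note that \eqref{cube} holds with $\varrho^*$ in place of $|Vg|^{2\theta}$. We claim that
\begin{equation}\label{orth}
\Big|\int\varrho\,Uf_n\overline{Uf_{\tilde n}}\,dz\Big|\lesssim E(1+|n-\tilde n|)^{-N}\|f_n\|_2\|f_{\tilde n}\|_2 .
\end{equation}
For bounded $|n-\tilde n|$ this follows from Cauchy--Schwarz. Otherwise, for $\xi,\tilde\xi$ in the doubles of the two cubes,
\[
\frac{n-\tilde n}{|n-\tilde n|}\cdot\nabla_x\,\lambda\big(\phi(z,\xi)-\phi(z,\tilde\xi)\big)=\mu|n-\tilde n|\,p(z,\xi,\tilde\xi),
\]
where $p\sim1$ has bounded derivatives in $(z,\xi/\sigma,\tilde\xi/\sigma)$. Integrate by parts $N$ times in this direction. This replaces $\varrho$ by an amplitude that is $\lesssim|n-\tilde n|^{-N}\varrho^*(z)$, as are its derivatives in $(\xi/\sigma,\tilde\xi/\sigma)$. Separating these variables and using Cauchy--Schwarz and \eqref{cube}, we obtain \eqref{orth}.

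Summing \eqref{orth} over $n,\tilde n$ gives $\int\varrho|Uf|^2\lesssim E\|f\|_2^2$. This completes the proof of Proposition \ref{prop}.\qed

\subsection{Conclusion}\label{concl}
Let $\|f\|_2=\|g\|_2=1$, $u=\lambda^{d/2}T_\lambda f$ and $v=\mu^{d/2}\tilde T_\mu g$. By H\"ormander's bound and \eqref{hani},
\begin{equation}\label{basic}
\|u\|_2+\|v\|_2\lesssim1,\qquad\|uv\|_2^2\lesssim\min(\lambda,\mu)^{d-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{weighted}]
H\"older's inequality and \eqref{basic} give
\[
\int|u|^2|v|^{2\theta}\le\|u\|_2^{2-2\theta}\|uv\|_2^{2\theta}\lesssim\min(\lambda,\mu)^{(d-1)\theta}.
\]
This settles the cases $m=0$ and $\lambda\ge\mu^2$.

For the rest, translate a point $(z_0,\xi_0,\eta_0)$ as in \eqref{trans} to the origin. Choose linear coordinates in which $\nu_1,\nu_2$ at this point become $\partial_t,\partial_s$. Then $\partial_t\partial_\xi\phi=\partial_s\partial_\eta\psi=0$ at the origin, and a linear change of $\xi$ makes $\partial_x\partial_\xi\phi=\mathrm{Id}$ there. In these coordinates the second fundamental form of $S_\phi$ is $\partial_t\partial_\xi^2\phi$, and the common tangent space corresponds to $\{\xi_1=0\}$.

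Diagonalize the form on this subspace by rotating $(\xi_2,\dots,\xi_d)$ and $(x_2,\dots,x_d)$ together. Ordering the coordinates suitably, we get $\det H\ne0$. Finally, a linear change of $\eta$ makes $\partial_y\partial_\eta\psi=\mathrm{Id}$. The pair is now $(1,\delta)$-normalized for every $\delta>0$. By compactness, a fine partition of the amplitudes and \eqref{sep} reduce the theorem to finitely many applications of Proposition \ref{prop}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
We must show that $\|uv\|_q\lesssim\mu^{d-(d+1)/q}\Gamma_q$. The exponents in \eqref{gamma} are continuous and piecewise affine in $1/q$. By H\"older's inequality, it suffices to consider the endpoints of the five ranges.

The cases $q=1,2$ follow from \eqref{basic}. The case $q=\infty$ follows from $|u|\lesssim\lambda^{d/2}$ and $|v|\lesssim\mu^{d/2}$. This finishes the proof for $m=0$, so let $m\ge1$. Applying Theorem \ref{weighted} in both orders, we have
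\begin{equation}\label{two}
\int|u|^2|v|^{2\theta}\lesssim\big(\kappa^{\frac m2}\mu^{d-1-\frac m2}\big)^\theta,\qquad
\int|v|^2|u|^{2\theta}\lesssim\big(\mu^{d-1-\frac m2}\big)^\theta .
\end{equation}

For $q=\frac{m+4}{m+2}=1+\theta$, the function $|uv|^q$ is the geometric mean of the two integrands. By Cauchy--Schwarz,
\[
\|uv\|_q\lesssim\kappa^{\frac m{2(m+4)}}\mu^{\frac{2d-2-m}{m+4}}=\mu^{d-\frac{d+1}q}\kappa^\alpha .
\]

For $q=\frac{m+2}{m+1}$ we have $\frac1q=\frac12+\frac{1-\theta}2$, and hence
\[
\|uv\|_q\le\big\|v|u|^\theta\big\|_2\|u\|_2^{1-\theta}\lesssim\mu^{\frac{d-1-m/2}{m+2}}=\mu^{d-\frac{d+1}q+\beta}.
\]

For $q=2+\frac4m$ we localize as in the preceding proof. By \eqref{tail} and \eqref{stat} with $\eps=1$, which do not involve $\mu$, we have $|K(z,w)|\lesssim\lambda^d(\lambda|t_z-t_w|)^{-m/2}$. Interpolating with \eqref{energy}, the fixed-time pieces of $\mathcal U\mathcal U^*$ have $L^{q'}\to L^q$ norm $\lesssim\lambda^{(d-m/2)\theta}|t_z-t_w|^{-2/q}$. The Hardy--Littlewood--Sobolev inequality then gives the Stein--Tomas bound $\|\mathcal Uf\|_q\lesssim\lambda^{d/2-(d+1)/q}$. Multiplying by $\|v\|_\infty\lesssim\mu^{d/2}$ finishes the proof.
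\end{proof}

\subsection{Sharpness}\label{sharp}
Split $x=(s,x',x'')$ and $\eta=(\eta_1,\eta',\eta'')$ in the same way as $\xi$, and take
\[
\phi=x\cdot\xi+t|\xi'|^2,\qquad\psi=y\cdot\eta+s|\eta'|^2 .
\]
Let $a,b$ have small supports and equal one near the origin. The hypotheses of Theorem \ref{main} hold at the origin, and therefore on these supports. For a small fixed $c$ and $\ell=(\ell_0,\ell_1,\ell',\ell'')\in(0,1]^4$, let
\[
\Pi=\{|t|\le c\ell_0,\ |s|\le c\ell_1,\ |x'|\le c\ell',\ |x''|\le c\ell''\}.
\]
Suppose that $\ell_1,\ell',\ell''\ge1/\lambda$ and $\ell_0\le\lambda\ell'^2$. Let $f$ be the normalized indicator of
\[
\{|\xi_1|\le c/(\lambda\ell_1),\ |\xi'|\le c/(\lambda\ell'),\ |\xi''|\le c/(\lambda\ell'')\}.
\]
Then $\lambda\phi=O(c)$ on $\Pi\times\supp f$, so $|u|\gtrsim(\ell_0/|\Pi|)^{1/2}$ on $\Pi$. In the same way, if $\ell_0,\ell',\ell''\ge1/\mu$ and $\ell_1\le\mu\ell'^2$, we can make $|v|\gtrsim(\ell_1/|\Pi|)^{1/2}$ on $\Pi$. In that case
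\[
\|uv\|_q\gtrsim(\ell_0\ell_1)^{\frac12}|\Pi|^{\frac1q-1},\qquad|\Pi|\sim\ell_0\ell_1\ell'^{\,m}\ell''^{\,d-1-m}.
\]
The three admissible choices
\[
\ell=\Big(1,1,\frac1{\sqrt\mu},\frac1\mu\Big),\qquad\Big(1,\frac1\kappa,\frac1{\sqrt{\kappa\mu}},\frac1\mu\Big),\qquad\Big(\frac\kappa\mu,\frac1\mu,\frac1\mu,\frac1\mu\Big)
\]
give the first three lines of \eqref{gamma}, in order.

For the last two lines, let $g$ be the normalized indicator of $B_c$, so that $|v|\gtrsim\mu^{d/2}$ on $B_{2c/\mu}$. Take $f$ as above with $\ell=(\frac1\mu,\frac1\lambda,\frac1{\sqrt{\lambda\mu}},\frac1\lambda)$ and $\ell=(\frac1\lambda,\frac1\lambda,\frac1\lambda,\frac1\lambda)$ respectively. Then $\|uv\|_q\gtrsim\mu^{d/2}\ell_0^{1/2}|\Pi|^{1/q-1/2}$, which is the required bound in each case. Theorem \ref{main} is proved.\qed

\section{Bilinear Strichartz Estimates}\label{s3}

\subsection{The parametrix}
We use the construction of \cite[\S2]{BGT}, which is also reviewed in \cite[\S3]{Ha}. Each point of $M$ has a coordinate neighborhood in which the following holds for $|T|$ less than a fixed constant. If $f_j$ has frequency $N_j$ and norm one, then
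\[
e^{iT\Delta/N_j}f_j(X)=N_j^{\frac d2}\int e^{iN_j\varphi(T,X,\xi)}a_j(T,X,\xi)\tilde f_j(\xi)\,d\xi+R_j(T,X),
\]
with $\|\tilde f_j\|_2+\|R_j\|_\infty\lesssim1$. The amplitudes are bounded in $C^\infty$ and supported where $|\xi|\sim1$. The phase is smooth and solves
\[
\partial_T\varphi+\langle\mathsf g^{-1}(X)\nabla_X\varphi,\nabla_X\varphi\rangle=0,\qquad\varphi(0,X,\xi)=X\cdot\xi,
\]
where $\mathsf g$ is the metric.

\subsection{Proof of Theorem \ref{manifold}}
Take $m=d-1$, so that $\theta=\frac2{d+1}$. Evaluate both solutions at time $T/N_1$. Then $u_j$ has frequency parameter $N_j$ and phase $\varphi(\eps_jT,X,\xi)$, where $\eps_j=N_j/N_1$. By conservation of mass and translation in time, it suffices for \eqref{Mw} to show that
\begin{equation}\label{Mloc}
\int|u_i|^2|u_j|^{2\theta}\,dT\,dX\lesssim N_1^{1-\theta},\qquad\{i,j\}=\{1,2\},
\end{equation}
where the integral is over a neighborhood of fixed size of a point $(0,X_0)$. Terms containing a remainder are $\lesssim1$, since the main terms are bounded in $L^2$ and $\theta\le1$.

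In the main terms, localize the frequency variables near points $\xi^i$ and $\xi^j$. Put $V_k=2\mathsf g^{-1}(X_0)\xi^k$ and $E_1=\eps_jV_j-\eps_iV_i$. Since $\eps_1=1$ and $\eps_2\le c$, we have $|E_1|\sim1$. Let $E_2,\dots,E_d$ be an orthonormal basis of $E_1^\perp$, and define new coordinates $z=(t,s,x_2,\dots,x_d)$ by
\[
(T,X)=(0,X_0)+t(1,\eps_iV_i)+s(1,\eps_jV_j)+\sum_{k\ge2}x_k(0,E_k).
\]
This map and its inverse have bounded derivatives.

Let $\phi=\varphi(\eps_iT,X,\xi)$ and $\psi=\varphi(\eps_jT,X,\eta)$. Both are bounded in $C^\infty$, and so is
\[
\eps_i^{-1}\partial_t\phi=(\partial_T\varphi+V_i\cdot\nabla_X\varphi)(\eps_iT,X,\xi).
\]
At $z=0$ this function equals $V_i\cdot\xi-\langle\mathsf g^{-1}(X_0)\xi,\xi\rangle$. It has a critical point at $\xi^i$, and its Hessian is uniformly negative definite. At the base point we also have
\[
\partial_x\nabla_\xi\phi=(E_1,E_2,\dots,E_d),\qquad\partial_s\nabla_\eta\psi=0,\qquad\partial_y\nabla_\eta\psi=(-E_1,E_2,\dots,E_d).
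\]
After affine changes of $\xi$ and $\eta$, the pair is therefore $(\eps_i,\delta)$-normalized for every $\delta>0$, with data independent of $N_1$, $N_2$ and the base point. Proposition \ref{prop} and \eqref{sep} bound the main term by
\[
(N_i/\eps_i)^{\frac{(d-1)\theta}2}=N_1^{1-\theta}.
\]
This proves \eqref{Mloc}, and hence \eqref{Mw}.

By Cauchy--Schwarz, \eqref{Mw} gives $\int|u_1u_2|^{1+\theta}\lesssim N_1^{-\theta}$, which is \eqref{Mq} at $q=\frac{d+3}{d+1}$. At $q=2$, the bound $N_2^{(d-1)/2}N_1^{-1/2}$ is \cite[Theorem 1.2]{Ha}. H\"older's inequality gives the exponents in between.\qed

\section{Further Results and Remarks}\label{s4}

\subsection{A lower bound for all phases}
The third line of \eqref{gamma} cannot be improved for any pair of operators whose product is not identically zero.

\begin{proposition}\label{every}
Suppose that $a(z_0,\xi_0)b(z_0,\eta_0)\ne0$ at some point. Then for $1\le q\le2$ and $1\le\mu\le\lambda$,
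\[
\Lambda_q(\lambda,\mu)\gtrsim\lambda^{-\frac d2}\mu^{\frac d2-\frac{d+1}q}\kappa^{\frac1q-\frac12}.
\]
\end{proposition}

\begin{proof}
We let the low frequency wave focus repeatedly along a high frequency beam; compare the ``trains'' of \cite{GZZ}. The equation $\nabla_\xi\phi(z,\xi_0)=\nabla_\xi\phi(z_0,\xi_0)$ defines a smooth curve through $z_0$. For a small $c$, choose $n=\lceil\kappa\rceil$ points $z_k$ along it, starting at $z_0$ and spaced $c/\mu$ apart. Let $B^k$ be the ball of radius $c/(3\mu)$ about $z_k$. These balls are disjoint.

Take $f=e^{-i\lambda\phi(z_0,\xi)}\one_{|\xi-\xi_0|\le c\mu/\lambda}$. For $z\in B^k$, Taylor's formula shows that $\lambda(\phi(z,\xi)-\phi(z_0,\xi))$ varies by $O(c^2+c^3\kappa\mu/\lambda)=O(c^2)$ on $\supp f$. Hence $\lambda^{d/2}|T_\lambda f|\gtrsim\mu^{d/2}\|f\|_2$ on every $B^k$.

Let $g_k=e^{-i\mu\psi(z_k,\eta)}\one_{|\eta-\eta_0|\le c}$ and $g=\sum_k\pm g_k$, with independent random signs. Then $\mathbb E\|g\|_2^q\lesssim n^{q/2}$, while Jensen's inequality gives $\mathbb E|\tilde T_\mu g|^q\ge|\tilde T_\mu g_k|^q\gtrsim1$ on $B^k$. Therefore
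\[
n\mu^{-(d+1)}(\mu/\lambda)^{dq/2}\lesssim\Lambda_q(\lambda,\mu)^q\,n^{q/2},
\]
which is the assertion.
\end{proof}

\subsection{Surfaces with different ranks}
The bound at $q=\frac{m+2}{m+1}$ used only the second inequality in \eqref{two}. So if $S_\psi$ is $m$-curved and $S_\phi$ is merely transversal to it, Theorem \ref{main} holds for $1\le q\le2$ with $\kappa$ replaced by $\mu$. In this range, then, curvature of $S_\phi$ is not needed when $\lambda\ge\mu^2$ or $q\le\frac{m+2}{m+1}$.

This variant is also sharp. Take $\phi=x\cdot\xi$ in \S\ref{sharp}. The constraint $\ell_0\le\lambda\ell'^2$ disappears, so the first three boxes are admissible with $\kappa=\mu$.

If the two ranks are positive and different, Theorem \ref{weighted} applies to each surface with its own rank. We do not determine the optimal bound for such a pair of ranks.

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998), 253--283.

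\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.

\bibitem{C} T. Candy, \emph{Multi-scale bilinear restriction estimates for general phases}, Math. Ann. 375 (2019), 777--843.

\bibitem{GZZ} S. Gan, C. Zhang and Z. Zhu, \emph{Sharp endpoint multilinear estimates for oscillatory integrals and spectral clusters}, arXiv:2606.26550.

\bibitem{Ha} Z. Hani, \emph{A bilinear oscillatory integral estimate and bilinear refinements to Strichartz estimates on closed manifolds}, Anal. PDE 5 (2012), 339--363; arXiv:1008.2827.

\bibitem{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973), 1--11.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{L} S. Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. 241 (2006), 56--98.

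\bibitem{LV} S. Lee and A. Vargas, \emph{Sharp null form estimates for the wave equation}, Amer. J. Math. 130 (2008), 1279--1326.

\bibitem{ST} R. Schippa and D. Tataru, \emph{Wave packet decompositions and sharp bilinear estimates for rough Hamiltonian flows}, arXiv:2509.23551.

\bibitem{So} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge University Press, 1993.

\bibitem{T1} T. Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. 238 (2001), 215--268.

\bibitem{T2} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003), 1359--1384.

\bibitem{Te} F. Temur, \emph{The endpoint $k$-linear restriction estimate for curved surfaces in $\R^n$}, arXiv:2612.45401.

\bibitem{W} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001), 661--698.

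\end{thebibliography}

\end{document}
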